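\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\lf}{\mathfrak{l}}

\title[Isometric actions with rough transverse dynamics]{Isometric actions of rank one groups with integrable normal bundle: Rough transverse dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that three regularity properties of homogeneous actions fail for pseudo-Riemannian isometries, and for isometric actions of $\SO_0(n,1)$ and $\SU(n,1)$. On a compact locally symmetric space, the ergodic components of the volume can be nowhere differentiable hypersurfaces, with no smooth orbit closure at all. On a complete locally symmetric space of finite volume, almost every orbit can be dense without the action being ergodic. Finally, Gromov's open-dense theorem is false in class $C^k$ for every finite $k$: there are compact $C^k$ pseudo-Riemannian manifolds that have an ergodic isometry and are nowhere locally homogeneous.
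\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected noncompact simple Lie group acting on a connected manifold $M$ and preserving a pseudo-Riemannian metric of finite volume. The basic examples are double coset spaces $K\backslash H/\Lambda$, where $H$ contains $G$, $\Lambda$ is a lattice and $K$ is a compact group centralizing $G$. Zimmer's program \cite{Zimmer-prog} asks how far a general action can be from these. Gromov and D'Ambra expressed the broader hope that all large groups of automorphisms of rigid geometric structures, simple or not, are close to being classifiable \cite{Gromov,DG}.

Quiroga-Barranco \cite{Quiroga} approached the problem through the directions transverse to the foliation $\OO$ by orbits. Suppose that the metric is complete, some orbit is dense, the orbits are nondegenerate and the normal bundle $T\OO^\perp$ is integrable. He proved that a finite cover of $M$ is then a quotient of a product $G\times N$. If $M$ is compact and $T\OO^\perp$ is Riemannian, he obtained a double coset space. He also conjectured that a dense orbit, an invariant metric and a suitable transverse structure characterize double coset actions.

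In higher rank an algebraic description is expected; see \cite{Fisher,Melnick} for surveys and \cite{RHW} for recent work. In rank one, lattices have many nonsuperrigid representations, and suspensions provide further examples. One may still hope that every isometric action keeps the following qualitative features of the homogeneous ones.
\begin{itemize}
\item[(R1)] Almost every orbit closure is the image of a smooth map.
\item[(R2)] An action with a dense orbit is ergodic.
\item[(R3)] If there is a dense orbit, then the metric is locally homogeneous on a dense open set.
\end{itemize}
For double coset actions, (R1) and (R2) follow from Ratner's theorems \cite{Ratner}. For $C^\infty$ metrics and any group of isometries, (R3) is Gromov's open-dense theorem \cite{Gromov,Benoist}. Its proofs use a number of derivatives that grows with the dimension, which raises the question of whether some fixed number would do.

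We prove that (R1) and (R2) are false for analytic metrics, and that (R3) is false in every finite differentiability class. Each failure occurs for a single isometry, and also for every $G$ with the following property:
\begin{equation}\tag{$*$}
\text{$G$ has a cocompact lattice with infinite abelianization.}
\end{equation}
This holds for $\SO_0(n,1)$, $n\geq2$, by \cite{Millson}, and for $\SU(n,1)$ by \cite{Kazhdan}. All our $G$-actions have nondegenerate orbits and integrable normal bundle. Manifolds are second countable, and measure-theoretic terms refer to the pseudo-Riemannian volume.

\begin{theorem}\label{thm-compact}
There is a compact, complete, locally symmetric pseudo-Riemannian manifold $Y$ of signature $(3,3)$, with an isometry $f$, such that:
\begin{enumerate}
\item the ergodic components of $f$ are the fibers of a continuous invariant fibration $u:Y\to\R/\Z$, and almost every orbit is dense in its fiber,
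\item every fiber of $u$ is, in local analytic coordinates, the graph of a nowhere differentiable function,
\item no orbit closure is the image of a manifold under a $C^\infty$ map,
\item every invariant function of class $C^1$ is constant.
\end{enumerate}
Furthermore, every $G$ satisfying $(*)$ has an isometric action with properties (1)--(4) on a compact, complete, locally symmetric manifold.
\end{theorem}

Thus the failure of homogeneity cannot be repaired by passing to ergodic components, to orbit closures or to a dense open set. The $G$-actions in the next result satisfy all the hypotheses of the splitting theorem \cite[Theorem~1.1]{Quiroga}. They show that the dense orbit hypothesis used there is strictly weaker than ergodicity.

\begin{theorem}\label{thm-cusp}
There is a complete, locally symmetric pseudo-Riemannian manifold of signature $(3,3)$ and finite volume, with an isometry $f$, such that:
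\begin{enumerate}
\item almost every orbit is dense,
\item $f$ is not ergodic,
\item every invariant set of positive measure meets every nonempty open set in positive measure.
\end{enumerate}
Furthermore, every $G$ satisfying $(*)$ has an isometric action with properties (1)--(3) on a complete, locally symmetric manifold of finite volume.
\end{theorem}

We call a metric \emph{locally homogeneous at $x$} if the germs of Killing fields at $x$ span the tangent space. This is the form of homogeneity that Gromov's theorem provides.

\begin{theorem}\label{thm-Ck}
For every integer $k\geq3$ there is a compact analytic manifold $Q$ of dimension $8k+28$, with a complete pseudo-Riemannian metric of class $C^k$, such that:
\begin{enumerate}
\item some analytic diffeomorphism of $Q$ is an ergodic isometry,
\item the metric is not locally homogeneous at any point.
\end{enumerate}
Furthermore, every $G$ satisfying $(*)$ has an ergodic analytic action on a compact manifold that preserves a complete $C^k$ metric with property (2).
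\end{theorem}

In particular, the number of derivatives required by the open-dense theorem must grow at least linearly with the dimension.

These are negative results. They limit what a classification in rank one can say, but they do not supply one, and they say nothing about higher rank. They also leave open whether, for a $C^\infty$ metric on a compact manifold with a dense orbit of isometries, the dense open set in (R3) is everything. Our proof of Theorem~\ref{thm-cusp} depends on cusps, and we expect that this cannot be avoided.

\begin{conjecture}
A group of isometries of a compact analytic pseudo-Riemannian manifold that has a dense orbit is ergodic.
\end{conjecture}

All three constructions use one function $\theta$, the boundary value of an Eichler integral \cite{Eichler}. It trivializes a cocycle of a Fuchsian group with values in polynomials of degree $m$, and has about $m/2$ derivatives. Such functions are classical; see \cite{BLZ}. For $m=1$ they describe the limit curves studied by Barbot \cite{Barbot}, and for $m=2$ they are the Zygmund vector fields of Teichm\"uller theory \cite{GL}. The same loss of regularity appears in the cohomological equation of the horocycle flow \cite{FF}. We claim no novelty for Section~\ref{sec-primitives}, which proves what we need about $\theta$.

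Obtaining irregular dynamics from an irregular coboundary goes back to Furstenberg \cite{Furstenberg} and, in finite differentiability, to de la Llave \cite{Llave}. Our contribution is to make this happen for isometries. In Section~\ref{sec-compact} we do so on two-sided quotients of a group with a bi-invariant metric, deformed in the spirit of Goldman \cite{Goldman} and Ghys \cite{Ghys}. Section~\ref{sec-cusp} treats lattices with cusps. In Section~\ref{sec-Ck} we use $\theta$ to perturb a Riemann extension in the sense of \cite{PW}, and we detect its irregularity in the curvature.

\section{Boundary primitives of polynomial cocycles}\label{sec-primitives}

Let $S=\SL(2,\R)$, with Lie algebra $\s$ and a left invariant Riemannian metric. Write $e_1=(1,0)\in\R^2$, regarded as a column vector, and
$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
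$$
Fix $m\geq1$. The group $S$ acts on functions on $\R^2$ by $(gP)(w)=P(g^{-1}w)$. Let $V$ be the space of homogeneous polynomials of degree $m$ in $x_1,x_2$, and let $V_\Z$ be the lattice of those with integer coefficients.

Let $\Gamma\subset S$ be a torsion-free lattice, and put $B=\Gamma\backslash S$. If $B$ is not compact, we assume that $m$ is even. Let $c:\Gamma\to V$ be a cocycle, so that $c(\gamma\gamma')=c(\gamma)+\gamma c(\gamma')$. It is a coboundary if $c(\gamma)=P-\gamma P$ for some $P\in V$.

When $B$ is compact there are cocycles that are not coboundaries. Indeed, $\Gamma$ is then a surface group of some genus $p\geq2$, with $2p$ generators and one relation. So the cocycles form a space of dimension at least $(2p-1)\dim V$, while the coboundaries have dimension at most $\dim V$.

For a smooth map $\varphi:S\to V$ and $X\in\s$, put
$$
D_X\varphi(g)=g^{-1}\,\frac{d}{dt}\Big|_{t=0}\varphi(g\exp tX).
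$$

\begin{lemma}\label{lem-height}
There is a smooth right $\SO(2)$-invariant map $\varphi:S\to V$ with $\varphi(\gamma g)=\gamma\varphi(g)+c(\gamma)$. The maps $D_X\varphi$ are $\Gamma$-invariant. We can choose $\varphi$ so that
$$
\|D_X\varphi\|\leq C\|X\|\,\hgt^{\kappa}
$$
for some constants $C,\kappa$ and some function $\hgt\geq1$ on $B$ whose logarithm is Lipschitz and integrable. If $B$ is compact, we can take $\hgt=1$.
\end{lemma}

\begin{proof}
The map $\varphi$ is a section of a bundle of affine spaces over the surface $B/\SO(2)$. Hence it exists, and we may prescribe it in the cusps. The invariance of $D_X\varphi$ is immediate, and this settles the compact case.

Conjugate a cusp to $\infty$ in the upper half-plane, so that its stabilizer is generated by $\gamma=\pm n_\ell$ with $\ell>0$. Since $m$ is even, the affine map $P\mapsto\gamma P+c(\gamma)$ is unipotent. It therefore equals $\exp(\ell N)$ for an element $N$ of the Lie algebra of the affine group of $V$. For large $y$ put $\varphi(x+iy)=\exp(xN)\cdot0$. On the strip $0\leq x\leq\ell$, the derivative of $\varphi$ along a unit vector is $O(y)$, and $g^{-1}$ acts on $V$ with norm $O(y^{m/2})$. So we can take for $\hgt$ a constant multiple of $y$ in each cusp, extended by $1$. Its logarithm is integrable for the measure $y^{-2}dx\,dy$.
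\end{proof}

\begin{proposition}\label{prop-theta}
There is a measurable function $\theta$, defined on a conull subset $W\subset\R^2\setminus\{0\}$ invariant under $\Gamma$ and nonzero scalars, such that
\begin{equation}\label{eq-theta}
\theta(tw)=t^m\theta(w),\qquad \theta(\gamma w)=\theta(w)+c(\gamma)(\gamma w)
\end{equation}
for all $w\in W$, $t\neq0$ and $\gamma\in\Gamma$. If $B$ is compact, then $W=\R^2\setminus\{0\}$ and $\theta$ is of class $C^j$ for every integer $0\leq j<m/2$.
\end{proposition}

\begin{proof}
Let $S_0$ be the set of $g\in S$ with $\log\hgt(ga_t)=o(t)$ as $t\to+\infty$. It is conull by Birkhoff's theorem, and equals $S$ in the compact case. It is invariant on the left under $\Gamma$. It is invariant on the right under every upper triangular matrix $b$, because $a_{-t}ba_t$ is bounded for $t\geq0$. Put $W=S_0e_1$.

Let $\omega=D_X\varphi$, where $X$ generates $a_t$. Since $(ga_t)^{-1}ge_1=e^{-t/2}e_1$, we have
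\begin{equation}\label{eq-integral}
\varphi(ga_T)(ge_1)=\varphi(g)(ge_1)+\int_0^Te^{-mt/2}\,\omega(ga_t)(e_1)\,dt .
\end{equation}
For $g\in S_0$ this converges as $T\to+\infty$, by Lemma~\ref{lem-height}.

The limit depends only on $ge_1$. Indeed $gn_sa_T=ga_Tn_{se^{-T}}$, so for large $T$
$$
\big|\big(\varphi(gn_sa_T)-\varphi(ga_T)\big)(ge_1)\big|\leq C'e^{-mT/2}\,\hgt(ga_T)^\kappa,
$$
which tends to $0$. Call the limit $\theta(ge_1)$. Replacing $g$ by $\pm ga_s$ gives the first identity in \eqref{eq-theta}, and replacing $g$ by $\gamma g$ gives the second.

If $B$ is compact, all left invariant derivatives of $\omega$ are bounded. Since $\|\Ad(a_{-t})\|=O(e^t)$, the derivatives of order $j$ of $g\mapsto\omega(ga_t)$ are $O(e^{jt})$. So for $j<m/2$ the limit of \eqref{eq-integral} is of class $C^j$.
\end{proof}

The exponent $m/2$ cannot be improved at any point.

\begin{proposition}\label{prop-rough}
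Suppose that $B$ is compact and that $c$ is not a coboundary. Then there is $\delta>0$ such that, for every $g\in S$, every $r>0$ and every polynomial $q$ of degree at most $m$,
$$
\max_{|s|\leq r}\big|\theta(g(1,s))-q(s)\big|\geq\delta\,r^{m/2}.
$$
In particular, $s\mapsto\theta(g(1,s))$ is not analytic near $0$. If $m=2$, it is not differentiable at $0$.
\end{proposition}

\begin{proof}
Let $d(g)$ be the distance in $C[-1,1]$ from $s\mapsto\theta(g(1,s))$ to the polynomials of degree at most $m$. The function $d$ is continuous, and it is $\Gamma$-invariant by \eqref{eq-theta}.

Suppose that $d(g)=0$. By homogeneity, $\theta$ agrees with an element of $V$ on a nonempty open cone symmetric about the origin. The lattice $\Gamma$ acts minimally on the projective line, so by \eqref{eq-theta} the function $\theta$ is locally polynomial on $\R^2\setminus\{0\}$. This set is connected, so $\theta\in V$. Then $c(\gamma)=\theta-\gamma\theta$ is a coboundary, a contradiction.

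By compactness, $d\geq\delta$ for some $\delta>0$. For $r=e^{-t}$ we have
$$
\theta(ga_t(1,s))=r^{-m/2}\,\theta(g(1,rs)),
$$
so $d(ga_t)\geq\delta$ is the required inequality. An analytic function is approximated by its Taylor polynomial of degree $m$ with error $O(r^{m+1})$. A function differentiable at $0$ is approximated by an affine one with error $o(r)$. This gives the last two claims.
\end{proof}

\section{Compact manifolds with rough orbit closures: Proof of Theorem~\ref{thm-compact}}\label{sec-compact}

We begin with two general facts. The first reduces our statements about $G$ to statements about one isometry.

Let $\Lambda\subset G$ be a cocompact lattice with a surjective homomorphism $\nu:\Lambda\to\Z$. Given an isometry $f$ of a pseudo-Riemannian manifold $Y$ of finite volume, define its \emph{suspension}
$$
M=(G\times Y)/\Lambda,\qquad (g,y)\lambda=(g\lambda,f^{-\nu(\lambda)}y).
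$$
We give $M$ the product of the Killing metric of $G$ and the metric of $Y$, and let $G$ act on the left.

\begin{lemma}\label{lem-suspension}
The $G$-action on $M$ is isometric, with nondegenerate orbits and integrable normal bundle. The manifold $M$ has finite volume, and it is compact, complete or locally symmetric whenever $Y$ is. The map $E\mapsto(G\times E)/\Lambda$ is a bijection from $f$-invariant subsets of $Y$ to $G$-invariant subsets of $M$ that respects closures, Borel sets and null sets. In particular, the orbit closures, invariant functions and ergodic components of the two actions correspond.
\end{lemma}

\begin{proof}
The map $G\times Y\to M$ is an isometric covering, and $M$ fibers over the compact manifold $G/\Lambda$ with fiber $Y$. The subsets of $G\times Y$ invariant under both $G$ and $\Lambda$ are exactly the sets $G\times E$ with $f(E)=E$. All the claims follow.
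\end{proof}

Next, let a torus $T$ act on the right on a probability space, preserving the measure. For a character $\chi$ of $T$, let $L^2_\chi$ be the space of $\phi\in L^2$ with $\phi(x\tau)=\chi(\tau)\phi(x)$.

\begin{lemma}\label{lem-Fourier}
Let $f$ be a measure preserving automorphism with $f(x\tau)=f(x)\alpha(\tau)$ for some automorphism $\alpha$ of $T$. Then every $f$-invariant function in $L^2$ lies in the closed span of the spaces $L^2_\chi$ with $\chi$ periodic under $\alpha$.
\end{lemma}

\begin{proof}
If $\phi=\sum\phi_\chi$ is invariant, then $\phi_{\chi\circ\alpha}=\phi_\chi\circ f$. Hence $\|\phi_\chi\|$ is constant on each $\alpha$-orbit of characters, and so it vanishes on the infinite ones.
\end{proof}

Now let $m$, $\Gamma$ and $c$ be as in Section~\ref{sec-primitives}. Let $L=S\ltimes V$, with product $(g,P)(g',P')=(gg',P+gP')$, and let $\Gamma_c=\{(\gamma,c(\gamma)):\gamma\in\Gamma\}$. Define
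$$
Y=\Gamma_c\backslash L/V_\Z .
$$
Right multiplication by $\tau\in V$ is $(g,P)\mapsto(g,P+g\tau)$. It makes $Y$ a principal bundle over $B$ with group $T=V/V_\Z$. The bi-invariant Haar measure of $L$ induces a finite measure $\mu$ on $Y$, which we normalize.

Right multiplication by $b\in S$ is $(g,P)\mapsto(gb,P)$. It descends to $Y$ when $b\in\SL(2,\Z)$. In this section and the next, $f$ is right multiplication by $n_1$.

If $m=2$, we identify the $S$-modules $V$ and $\s$. The formula
$$
\langle X+P,X'+P'\rangle=\mathrm{tr}(XP')+\mathrm{tr}(PX')
$$
then defines an $\Ad(L)$-invariant form of signature $(3,3)$ on the Lie algebra of $L$. A bi-invariant metric is complete and locally symmetric, so the same is true of the induced metric on $Y$. Its volume is proportional to $\mu$, and $f$ is an isometry.

For $w\in\R^2\setminus\{0\}$ consider the function on $L$, defined almost everywhere,
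\begin{equation}\label{eq-u}
u_w(g,P)=P(gw)-\theta(gw).
\end{equation}
By \eqref{eq-theta} it is invariant under $\Gamma_c$. Right multiplication by $\tau\in V$ adds the constant $\tau(w)$ to it, and right multiplication by $b\in S$ turns it into $u_{bw}$. Therefore $u_{e_1}$ induces an $f$-invariant function
$$
u:Y\to\R/\Z,\qquad u(y\tau)=u(y)+\xi(\tau),\quad\text{where }\xi(\tau)=\tau(e_1).
$$
Since $\xi(V_\Z)=\Z$, the kernel of $\xi:T\to\R/\Z$ is a subtorus $T_0$. The level set $Y_s=u^{-1}(s)$ meets almost every fiber of $Y\to B$ in a single $T_0$-orbit. Let $\mu_s$ be the probability measure on $Y_s$ obtained by integrating the Haar measures of these orbits over $B$. Then $\mu=\int\mu_s\,ds$.

\begin{proposition}\label{prop-decomposition}
Every $f$-invariant function in $L^2(Y,\mu)$ is a function of $u$. Hence $\mu=\int\mu_s\,ds$ is the ergodic decomposition of $\mu$. For almost every $s$, the orbit of $\mu_s$-almost every point is dense in the support of $\mu_s$.
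\end{proposition}

\begin{proof}
The matrix $n_1$ acts on $V^*$ by a single unipotent Jordan block, whose fixed line is $\R\xi$. So the periodic characters of $T$ are the characters $e^{2\pi ij\xi}$, $j\in\Z$, and these are fixed.

By Lemma~\ref{lem-Fourier}, an invariant function is a sum of invariant functions $\phi_j$ belonging to these characters. The function $e^{-2\pi iju}\phi_j$ is invariant under both $T$ and $f$. It is thus an $n_1$-invariant function on $B$, and it is constant by Moore's ergodicity theorem \cite[Chapter~2]{Zimmer-book}. This proves the first claim, and the others are standard consequences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-compact}]
Take $m=2$, $\Gamma$ cocompact and $c$ not a coboundary. Then $Y$ is compact and $u$ is continuous. The circle $\R x_1^2/\Z x_1^2\subset T$ is mapped isomorphically by $\xi$, so it identifies $Y$ with $Y_0\times\R/\Z$ and $u$ with the projection. The support of $\mu_s$ is $Y_s$, and Proposition~\ref{prop-decomposition} gives (1).

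The function $g\mapsto\theta(ge_1)$ is nowhere differentiable on $S$. To see this, restrict it to the right translates of a point by lower unipotent matrices and apply Proposition~\ref{prop-rough}. As local coordinates on $Y$ take $g$ and the three coefficients of $g^{-1}P$. One of these coefficients is $P(ge_1)$, and $Y_s$ is given locally by $P(ge_1)=\theta(ge_1)+\text{const}$. This proves (2).

The horocycle flow on $B$ is minimal \cite{Hedlund} and mixing. It has no nonconstant eigenfunctions, so its time one map is minimal as well. Hence every orbit closure $E$ of $f$ projects onto $B$, and it is contained in some $Y_s$.

Suppose that $E$ is the image of a $C^\infty$ map $\psi$ from a manifold. By Sard's theorem, the composition of $\psi$ with $Y\to B$ is a submersion at some point. So $Y\to B$ has a smooth local section $g\mapsto(g,P(g))$ with values in $Y_s$. Then $\theta(ge_1)=P(g)(ge_1)+\text{const}$ is smooth on an open set, a contradiction. This proves (3).

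Let $\phi$ be an invariant $C^1$ function. It is constant on almost every $Y_s$, and by continuity on all of them, so $\phi=\Phi\circ u$. Restricting to a $T$-orbit shows that $\Phi$ is $C^1$. If $\Phi'(s)\neq0$, then $u$ is $C^1$ near $Y_s$, and so $g\mapsto\theta(ge_1)$ is $C^1$ on an open set. This is impossible, which proves (4).

For the last claim, take the suspension of $f$. Properties (1), (2) and (4) follow from Lemma~\ref{lem-suspension}. If an orbit closure $(G\times E)/\Lambda$ were the image of a smooth map, we could pull that map back to the covering $G\times Y$ and project to $Y$. This would exhibit $E$ as a smooth image, so (3) holds too.
\end{proof}

\section{Dense orbits without ergodicity: Proof of Theorem~\ref{thm-cusp}}\label{sec-cusp}

In this section $m=2$, and $\Gamma$ is generated by $\gamma_0=n_2$ and its transpose $\gamma_1$. This group has finite index in $\SL(2,\Z)$ and is free on $\gamma_0,\gamma_1$. So there is a unique cocycle with
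$$
c(\gamma_0)=x_1^2,\qquad c(\gamma_1)=0 .
$$
The function $\theta$ is now only measurable, and it oscillates everywhere.

\begin{lemma}\label{lem-range}
Let $O\subset\R^2\setminus\{0\}$ and $I\subset\R/\Z$ be nonempty open sets. Then the set of $w\in O$ with $\theta(w)\in I$ modulo $1$ has positive measure.
\end{lemma}

\begin{proof}
The lines $\R\gamma e_1$, $\gamma\in\Gamma$, are dense in the projective line. So $O$ contains a point $w_0=r\gamma e_1$ with $r^2$ irrational. The element $\eta=\gamma\gamma_0\gamma^{-1}$ fixes $w_0$, and the cocycle identity gives
$$
c(\eta)=c(\gamma)-\eta c(\gamma)+\gamma c(\gamma_0).
$$
Hence $c(\eta)(w_0)=c(\gamma_0)(re_1)=r^2$, and $c(\eta^j)(w_0)=jr^2$ for all $j\geq0$.

Suppose that $I$ contains a ball of radius $2\varepsilon$. Choose $J$ so that every point of $\R/\Z$ is at distance less than $\varepsilon$ from some $jr^2$ with $0\leq j\leq J$. There is a neighborhood $O'$ of $w_0$ such that, for $w\in O'$ and $0\leq j\leq J$,
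$$
\eta^jw\in O,\qquad |c(\eta^j)(\eta^jw)-jr^2|<\varepsilon .
$$
By \eqref{eq-theta}, for almost every $w\in O'$ there is $j\leq J$ with $\theta(\eta^jw)\in I$ modulo $1$. One value of $j$ serves for a set of positive measure, and the image of that set under $\eta^j$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cusp}]
Let $Y$, $f$ and $u$ be as in Section~\ref{sec-compact}, for the present $\Gamma$ and $c$. Then $Y$ is complete, locally symmetric and of finite volume. The invariant function $u$ is uniformly distributed in $\R/\Z$, so (2) holds.

We claim that every $\mu_s$ has full support. Let $U\subset Y$ be open and nonempty, with preimage $\widetilde U\subset L$. The map $(g,P)\mapsto(g,P(ge_1))$ is open, so the image of $\widetilde U$ contains a product $O_1\times I$ of nonempty open sets in $S\times\R$. The map $g\mapsto ge_1$ is a submersion. By Lemma~\ref{lem-range}, the set of $g\in O_1$ with $\theta(ge_1)+s\in I+\Z$ therefore has positive measure. Over each such $g$, the $T_0$-orbit contained in $Y_s$ meets $U$, necessarily in a relatively open set. Thus $\mu_s(U)>0$, proving the claim.

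Proposition~\ref{prop-decomposition} now gives (1). It also shows that an invariant set of positive measure agrees, up to a null set, with $u^{-1}(A)$ for some $A\subset\R/\Z$ of positive measure. Its intersection with $U$ has measure $\int_A\mu_s(U)\,ds>0$, which gives (3). The statement about $G$ follows from Lemma~\ref{lem-suspension}.
\end{proof}

\section{Metrics of finite differentiability: Proof of Theorem~\ref{thm-Ck}}\label{sec-Ck}

Fix $k\geq3$ and put $m=2k+3$. Let $\Gamma$ be cocompact and let $c$ not be a coboundary. By Proposition~\ref{prop-theta}, $\theta$ is of class $C^{k+1}$.

The group $L$ need not have a bi-invariant metric, so we pass to its cotangent group. Let $\lf=\s\oplus V$ be the Lie algebra of $L$ and put $\widehat L=L\ltimes\lf^*$. The form
$$
\langle X+\alpha,X'+\alpha'\rangle=\alpha(X')+\alpha'(X)
$$
defines a bi-invariant metric on $\widehat L$. For this metric, the ideal $\lf^*$ equals its own orthogonal complement.

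The lattice $\lf_\Z=\mathfrak{sl}(2,\Z)\oplus V_\Z$ is preserved by the adjoint actions of $V_\Z$ and $\SL(2,\Z)$. Let $\lf^*_\Z$ be the dual lattice. Then $\Delta=V_\Z\ltimes\lf_\Z^*$ is a cocompact lattice in the radical $V\ltimes\lf^*$, and it is normalized by $\SL(2,\Z)$. Hence
$$
F_c=\Gamma_c\backslash\widehat L/\Delta
$$
is a compact manifold, fibered over $B$, on which $\SL(2,\Z)$ acts isometrically on the right. Let $F_0$ be the same manifold for the zero cocycle, and put
$$
Q=F_c\times F_0,\qquad \dim Q=4(m+4)=8k+28 .
$$
We denote by $h_0$ the analytic product metric on $Q$, and by $\nabla^0$ its connection.

Fix $a\in\SL(2,\Z)$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. Choose corresponding eigenvectors $w^+,w^-$ with $\det(w^+,w^-)=1$. Let $\pi:\widehat L\times\widehat L\to L\times L$ be the projection, and consider the pullbacks by $\pi$ of the functions
$$
u=P(gw^+)-\theta(gw^+),\qquad z=P'(g'w^-)
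$$
of $((g,P),(g',P'))\in L\times L$. By the remarks after \eqref{eq-u}, their differentials descend to closed $1$-forms of class $C^k$ on $Q$. Right multiplication by $(a,a)$ multiplies $du$ by $\lambda^m$ and $dz$ by $\lambda^{-m}$. It therefore preserves the $C^k$ tensor
$$
h=h_0+du\otimes dz+dz\otimes du .
$$

Let $\VV=\ker d\pi$, so that $\VV=\VV^\perp$. The $h_0$-gradients $U$ of $u$ and $Z$ of $z$ lie in $\VV$. Hence $du$ and $dz$ vanish on $U$ and $Z$. It follows that $h$ differs from $h_0$ by an endomorphism of square zero. So $h$ is a pseudo-Riemannian metric with the same volume as $h_0$.

\subsection*{An ergodic isometry}
Let $\s^*\subset\lf^*$ be the annihilator of $V$. It is normal in $\widehat L$ and central in the radical, and
$$
\widehat L/\s^*=S\ltimes(V\oplus V^*).
$$
So the torus $T_1=(\s^*/(\s^*\cap\lf^*_\Z))^2$ acts freely on $Q$ by right multiplication. It preserves $h_0$, $du$ and $dz$, and hence $h$. For $t\in T_1$, let $f_t$ be right multiplication by $(a,a)$ followed by $t$. This is an analytic isometry of $h$.

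\begin{lemma}\label{lem-ergodic}
For almost every $t\in T_1$, the isometry $f_t$ is ergodic.
\end{lemma}

\begin{proof}
The quotient $Q/T_1$ is a principal bundle over $B\times B$, whose group is a torus with Lie algebra $(V\oplus V^*)^2$. Since $m$ is odd, the eigenvalues of $a$ on this space are odd powers of $\lambda$. So only the trivial character is periodic. Moreover $a$ is mixing on $B$ by Moore's theorem, so $(a,a)$ is ergodic on $B\times B$. By Lemma~\ref{lem-Fourier}, $(a,a)$ is ergodic on $Q/T_1$.

The eigenvalues of $a$ on $\s^*$ are $\lambda^{\pm2}$ and $1$, so every periodic character $\chi$ of $T_1$ is fixed. On $L^2_\chi$, composition with $f_t$ equals $\chi(t)$ times composition with $(a,a)$. The latter operator has at most countably many eigenvalues. Thus, if $\chi\neq1$, then for almost every $t$ the space $L^2_\chi$ contains no nonzero $f_t$-invariant function. There are countably many characters. By Lemma~\ref{lem-Fourier}, for almost every $t$ every $f_t$-invariant function descends to $Q/T_1$, and so is constant.
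\end{proof}

\subsection*{The curvature}
We work on $\widehat L\times\widehat L$. Let $H^u$ and $H^z$ be the $\nabla^0$-Hessians of $u$ and $z$. Let $\nabla$ and $R$ be the connection and curvature of $h$, and let $R^0$ be the curvature of $h_0$.

\begin{lemma}\label{lem-Gauss}
We have
\begin{equation}\label{eq-connection}
\nabla_XX'=\nabla^0_XX'+H^u(X,X')Z+H^z(X,X')U
\end{equation}
and
\begin{equation}\label{eq-curvature}
\begin{split}
h(R(X,X')X',X)={}&h_0(R^0(X,X')X',X)+H^u(X,X)H^z(X',X')\\
&+H^z(X,X)H^u(X',X')-2H^u(X,X')H^z(X,X').
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Give $\R^2$ the metric $\langle(\alpha,\beta),(\alpha',\beta')\rangle=\alpha\beta'+\beta\alpha'$. Then $h$ is the metric induced on the graph of $(u,z)$ in $(\widehat L\times\widehat L)\times\R^2$. The ambient derivative along $X$ of the lift of $X'$ is the lift of $\nabla^0_XX'$ plus $(0,H^u(X,X'),H^z(X,X'))$.

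A vector $(0,\alpha,\beta)$ has tangential part $(\alpha Z+\beta U,0,0)$ and normal part $(-\alpha Z-\beta U,\alpha,\beta)$. The tangential parts give \eqref{eq-connection}. Two normal parts have inner product $\alpha\beta'+\beta\alpha'$, so the Gauss equation gives \eqref{eq-curvature}.
\end{proof}

Give $L\times L$ the bi-invariant connection $\frac12[\cdot,\cdot]$, whose geodesics are the translates of one-parameter subgroups. The homomorphism $\pi$ is affine for $\nabla^0$, so $H^u$ and $H^z$ are pulled back from $L\times L$. Since $U,Z\in\VV$, formula \eqref{eq-connection} shows that $\pi$ is also affine for $\nabla$. Thus it maps geodesics of $h$ to geodesics, and parallel fields to parallel fields.

This also shows that $h$ is complete. Write the velocity of a geodesic as $\zeta(s)$ in the left trivialization. By \eqref{eq-connection}, $\zeta'(s)$ is a continuous function of the position and velocity of the projected geodesic, which is defined for all $s$. So $\zeta$ extends to $\R$, and hence so does the geodesic.

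\begin{proposition}\label{prop-nonanalytic}
Every nonempty open subset of $Q$ contains an $h$-geodesic segment, with velocity $X(s)$, and a parallel field $X'(s)$ along it, such that the function
$$
\mathcal K(s)=h\big(R(X(s),X'(s))X'(s),X(s)\big)
$$
is not analytic.
\end{proposition}

\begin{proof}
In the preimage of the open set, choose a point at which $z=z_0\neq0$. Let $((g,P),(g',P'))$ be its image in $L\times L$. Define $E,A\in\s$ by
$$
Ew^+=w^-,\quad Ew^-=0,\qquad Aw^+=-w^+,\quad Aw^-=w^- .
$$
Choose tangent vectors $X,X'$ at our point that project to $(E,0)$ and $(0,A)$ in the left trivialization. Let $X(s)$ be the velocity of the geodesic tangent to $X$, and let $X'(s)$ be the parallel transport of $X'$.

The geodesic projects to $s\mapsto((g\exp sE,P),(g',P'))$. So $X(s)$ and $X'(s)$ project to $(E,0)$ and $(0,A)$ for all $s$. These two elements commute. Hence the bracket of $X(s)$ and $X'(s)$, computed in the Lie algebra of $\widehat L\times\widehat L$, lies in the isotropic subspace $\VV$. Since $h_0$ is bi-invariant,
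$$
h_0(R^0(X,X')X',X)=\tfrac14h_0([X,X'],[X,X'])=0
$$
along the geodesic.

The function $u$ depends only on the first factor and $z$ only on the second. So $H^u(X',\cdot)=0$ and $H^z(X,\cdot)=0$. Along $t\mapsto(g'\exp tA,P')$ we have $z=e^{mt}z_0$, and so $H^z(X',X')=m^2z_0$. Formula \eqref{eq-curvature} now gives
$$
\mathcal K(s)=m^2z_0\,\frac{d^2}{ds^2}\Big[P\big(g(w^++sw^-)\big)-\theta\big(g(w^++sw^-)\big)\Big].
$$
If $\mathcal K$ were analytic near $0$, then so would be $s\mapsto\theta(g(w^++sw^-))$. This contradicts Proposition~\ref{prop-rough}, applied to the matrix with columns $gw^+$ and $gw^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Ck}]
We have seen that $h$ is a complete $C^k$ metric on $Q$, and Lemma~\ref{lem-ergodic} gives (1).

Suppose that $h$ is locally homogeneous at a point $x$. A Killing field and its covariant derivative satisfy a linear first order system whose coefficients are built from the connection and the curvature. Hence the germs of Killing fields at $x$ are of class $C^k$ and form a finite-dimensional Lie algebra. By Lie's theorem, their flows define a local $C^k$ action of a Lie group, and this action is transitive near $x$. The orbit map is then a $C^k$ identification of a neighborhood of $x$ with an open subset of a local homogeneous space. In this chart $h$ is invariant under an analytic transitive action, so it is analytic.

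Since $k\geq3$, the change of chart preserves geodesics, parallel transport and curvature. Therefore every function $\mathcal K$ as in Proposition~\ref{prop-nonanalytic} is analytic along geodesic segments near $x$. This contradicts that proposition and proves (2).

Finally, let $M$ be the suspension of an ergodic $f_t$. By Lemma~\ref{lem-suspension}, it is compact and complete and the $G$-action is ergodic. It is locally isometric to $G\times Q$. So every nonempty open subset of $M$ contains a geodesic segment, tangent to the factor $Q$, with a nonanalytic function $\mathcal K$. The preceding argument shows that $M$ is not locally homogeneous at any point.
\end{proof}

\end{document}
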